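# Quaternionic hyperbolic lattices without the congruence subgroup property, and congruence RFRS towers in every dimension

Claude

*Autonomous unpublished manuscript*

**Abstract.** For every $n\ge2$ we show that infinitely many commensurability classes of uniform lattices in $\mathrm{Sp}(n,1)$, and infinitely many of nonuniform lattices, have infinite congruence kernel. They include $\mathrm{Sp}(n,1;\mathbb Z[i,j,k])$ and the lattices of minimal covolume. The method also applies to complex hyperbolic lattices that are not of simplest type. In the real hyperbolic case, we show that the principal $2$-congruence tower of $\mathrm O^+(n,1;\mathbb Z)$ is RFRS from level $8$ on, for every $n$. In particular, every Bianchi orbifold has a congruence cover that fibers over the circle.

## 1. Introduction

Agol and Stover [AS] compare the congruence covers of a rank one arithmetic manifold with the covers that come from its first homology. We address both sides of this comparison: whether congruence covers can be built from homology, and whether congruence covers account for essentially all finite covers. The second question is the congruence subgroup problem, and it is the subject of our main theorem.

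### The congruence subgroup problem

Let $\mathbf G$ be a simply connected almost simple group over a number field, viewed over $\mathbb Q$ by restriction of scalars. The *congruence kernel* of an arithmetic subgroup $\Gamma<\mathbf G(\mathbb Q)$ is
$$C(\Gamma)=\ker\big(\widehat\Gamma\to\mathbf G(\mathbb A_f)\big),$$
where $\widehat\Gamma$ is the profinite completion. Passing to a finite-index subgroup replaces $C(\Gamma)$ by an open subgroup. We say that $\Gamma$ has the *congruence subgroup property* (CSP) if $C(\Gamma)$ is finite.

Serre [Se] conjectured that arithmetic lattices in rank one Lie groups never have CSP. The state of the conjecture was as follows.

- In $\mathrm{SO}(n,1)$ it is known apart from the triality lattices for $n=7$, by work of Serre, Millson, Lubotzky, Li–Millson, Raghunathan–Venkataramana and others [Se, Mi, Lu1, LM, RV].
- In $\mathrm{SU}(n,1)$ it is known for lattices of simplest type, those defined by hermitian forms over CM fields, by Kazhdan's method [Kaz].
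- In $\mathrm{Sp}(n,1)$ with $n\ge2$, to my knowledge it was undecided for every lattice. See [Lu2, §4] and, for a 2026 account, [BK].

The usual way to disprove CSP is to find a finite-index subgroup with positive first Betti number. Lattices in $\mathrm{Sp}(n,1)$, $n\ge2$, have property (T), so this is impossible. They are also superrigid, and it has been suspected that they have CSP after all [Lu2, KK].

Every such lattice is arithmetic. It comes from a hermitian form over a totally definite quaternion algebra $D$ over a totally real field $F$, and it is uniform exactly when $F\ne\mathbb Q$; see [EK, §2]. Let $D_p$ be the quaternion algebra over $\mathbb Q$ ramified exactly at $p$ and $\infty$.

**Theorem A.** *Let $n\ge2$, let $F$ be any totally real number field, and let $p$ be any prime. The lattices in $\mathrm{Sp}(n,1)$ defined by $D=D_p\otimes_{\mathbb Q}F$ do not have the congruence subgroup property. Their congruence kernels contain $\mathbb Z_p$.*

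The case $p=2$ is that of Hamilton's quaternions $(-1,-1)_F$. It includes the Hurwitz and icosian lattices. By Emery–Kim [EK], it therefore includes the uniform and the nonuniform lattices of smallest covolume, for every $n$.

CSP implies superrigidity [BMS, §16]. Theorem A shows that the converse is false, even in the presence of property (T).

The same proof gives new cases of Serre's conjecture in $\mathrm{SU}(n,1)$.

**Theorem B.** *Let $D$ be a central division algebra of degree $d\ge2$ over a CM field $E$, with a positive involution $*$ of the second kind. Suppose $D$ splits at all places not above one rational prime $p$. Let $a=a^*\in D^\times$ have exactly one negative eigenvalue in $D\otimes_{\mathbb Q}\mathbb R\cong\prod M_d(\mathbb C)$. Let $h=\operatorname{diag}(1,\dots,1,a)$ have size $m\ge2$. Then the arithmetic subgroups of $\mathrm{SU}(h,D)$, which are lattices in $\mathrm{SU}(md-1,1)$, have congruence kernels containing $\mathbb Z_p$.*

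We do not treat the remaining quaternion algebras, the group $F_{4(-20)}$, or the case $m=1$ of Theorem B.

### Congruence RFRS towers

For a finitely generated group $\Delta$, let $\Delta^{(1)}_r$ be the intersection of the kernels of all homomorphisms $\Delta\to\mathbb Z$. A descending chain of finite-index subgroups $\Delta_j$ with trivial intersection is a *RFRS tower* if $(\Delta_j)^{(1)}_r\le\Delta_{j+1}$ for all $j$.

Agol and Stover found a congruence RFRS tower in $\mathrm O(4,1;\mathbb Z)$. They deduced fibering on a congruence cover for the Bianchi groups $\mathrm{PSL}_2(\mathcal O_d)$ with $d\not\equiv-1\pmod8$, and they treated six further values of $d$. Their proof uses a computer check that the level $4$ subgroup has no $2$-torsion in $H_1$. That condition fails in dimension $5$.

Let $\mathrm O^+(n,1;\mathbb Z)$ be the subgroup preserving each half of the light cone, and let $\Gamma(N)$ be its principal congruence subgroup of level $N$.

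**Theorem C.** *For all $n\ge2$ and all $N$ divisible by $8$, we have $\Gamma(N)^{(1)}_r\le\Gamma(2N)$. Hence $\Gamma(8)>\Gamma(16)>\Gamma(32)>\cdots$ is a RFRS tower.*

**Corollary D.** *Let $q$ be a quadratic form over a totally real field $F$, of signature $(n,1)$ at one real place and definite at the others, with $n\geq 3$. Let $\Gamma<\mathrm{SO}^+(q,F)$ be arithmetic.*

1. *Some congruence subgroup of $\Gamma$ has a RFRS tower of congruence subgroups.*
2. *Some congruence subgroup of $\Gamma$ maps onto $\mathbb Z$ with finitely generated kernel.*
3. *If $n=3$, a congruence cover of $\Gamma\backslash\mathbb H^3$ fibers over the circle. This applies to every Bianchi group.*

This answers Question 1 of [AS], due to Baker and Reid, for all real hyperbolic lattices of simplest type.

### The idea behind Theorem A

A CM elliptic curve acquires quaternionic endomorphisms when it is reduced at a supersingular prime. We use this to construct an abelian scheme $B$ with a line bundle $L$ such that a Fuchsian group $\Lambda$ acts on $(B,L)$, while the whole quaternionic lattice $\Gamma\supset\Lambda$ acts on the special fiber. Modulo each power of $p$, a finite-index subgroup of $\Gamma$ still acts. So the representations of $\Lambda$ on coherent cohomology are continuous for the profinite topology of $\Gamma$ (§2).

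If $\Gamma$ had CSP, these representations would be virtually semisimple, by the argument of [BMS, §16]. We exhibit one that is not (§3). Its construction is modelled on Kazhdan's theta classes [Kaz]. The use of equivariant coherent cohomology of abelian schemes to produce classes on arithmetic groups appears in the work of Kings and Sprang [KS].

Theorem C is proved independently in §6, using Borcherds's Weyl vectors.

## 2. A representation and its reductions

Let $B$ be an abelian scheme over a noetherian local ring $R$. Let $e$ be its zero section, $I$ the ideal sheaf of $e$, and $L$ a line bundle on $B$. Write $\operatorname{Aut}(B,L)$ for the group of automorphisms $\gamma$ of the group scheme $B$ such that $\gamma^*L\cong L$.

Since $H^0(B,\mathcal O_B)=R$, there is a unique such isomorphism that is the identity along $e$. These isomorphisms are compatible with composition and base change. Thus $\operatorname{Aut}(B,L)$ acts, by $\gamma\mapsto(\gamma^{-1})^*$, on the finitely generated $R$-module
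$$V(B,L)=H^1(B,L\otimes I).$$
If $R=k$ is a field and $H^0(B,L)=0$, there is an equivariant exact sequence
$$0\to e^*L\to V(B,L)\to H^1(B,L)\to0,\tag{1}$$
and the action on the line $e^*L\cong k$ is trivial.

From now on $k$ is a finite extension of $\mathbb Q_p$, with ring of integers $\mathcal O$ and residue field $\kappa$.

**Lemma 1.** *Let $(B,L)$ be defined over $\mathcal O$ and put $R=\mathcal O/p^j$. Then the reduction map $\operatorname{Aut}(B_R,L_R)\to\operatorname{Aut}(B_\kappa,L_\kappa)$ is injective, and its image has finite index.*

*Proof.* By Drinfeld's rigidity lemma [Kat, Lemma 1.1.3], the map $\operatorname{End}(B_R)\to\operatorname{End}(B_\kappa)$ is injective, and its image contains $p^c\operatorname{End}(B_\kappa)$ for some $c$. The additive group $\operatorname{End}(B_\kappa)$ is finitely generated. So the automorphisms of $B_\kappa$ congruent to $1$ modulo $p^c$ form a subgroup of finite index. They and their inverses lift to $B_R$. Hence a finite-index subgroup of $\operatorname{Aut}(B_\kappa,L_\kappa)$ acts on $B_R$.

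This subgroup permutes the classes in $\operatorname{Pic}(B_R)$ that restrict to $L_\kappa$. There are finitely many such classes, because the kernel of $\operatorname{Pic}(B_R)\to\operatorname{Pic}(B_\kappa)$ has a finite filtration by subquotients of the finite group $H^1(B_\kappa,\mathcal O_{B_\kappa})$. So the stabilizer of $L_R$ has finite index. ∎

**Proposition 2.** *Let $\Gamma\le\operatorname{Aut}(B_\kappa,L_\kappa)$, and let $\Lambda\le\operatorname{Aut}(B,L)$ be a subgroup that reduction embeds in $\Gamma$. Then the action of $\Lambda$ on $V=V(B,L)$ extends to a continuous action of the closure $\overline\Lambda$ of $\Lambda$ in $\widehat\Gamma$.*

*Proof.* Fix $j$ and put $R=\mathcal O/p^j$. By Lemma 1, a finite-index subgroup of $\Gamma$ acts on the finite set $V(B_R,L_R)$. Let $\Gamma_j$ be the kernel of this action. It has finite index in $\Gamma$.

The sheaves $I$ and $\mathcal O_B/I$ are flat over $\mathcal O$. So there is an exact sequence
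$$0\to L\otimes I\xrightarrow{\ p^j\ }L\otimes I\to L_R\otimes I_R\to0,$$
which gives a $\Lambda$-equivariant injection $V/p^jV\hookrightarrow V(B_R,L_R)$. Therefore $\Lambda\cap\Gamma_j$ acts trivially on $V/p^jV$.

The homomorphism from $\Lambda$ to the profinite group $\operatorname{Aut}_{\mathcal O}(V)=\varprojlim\operatorname{Aut}_{\mathcal O}(V/p^jV)$ is thus continuous for the topology induced from $\widehat\Gamma$. Hence it extends to $\overline\Lambda$. ∎

## 3. The extension does not split

In this section $B=T/\Omega$ is a complex abelian variety, and we compute cohomology analytically, by GAGA. Let $L$ have Appell–Humbert data $(H,\chi)$ [Mu, §§2–3]. Here $H$ is a hermitian form on $T$, linear in the first variable, and $\chi:\Omega\to\mathrm U(1)$ is a semicharacter.

Assume there are linear coordinates $v=(u,w,y)\in\mathbb C\times\mathbb C\times\mathbb C^{s}$ on $T$ in which
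$$H(v,v)=|u|^2-|w|^2+|y|^2.$$
Since $H$ has a negative eigenvalue, $H^0(B,L^N)=0$ for all $N\ge1$. Put $\|v\|^2=|u|^2+|w|^2+|y|^2$. Let $G=\mathrm{SU}(1,1)\times\mathrm U(s)$, acting on $(u,w)$ and on $y$.

**Proposition 3.** *Suppose $\Lambda\le\operatorname{Aut}(B,L)$ is a cocompact lattice in $G$. For all sufficiently large $N$, the sequence (1) for $L^N$ does not split over any finite-index subgroup of $\Lambda$.*

*Proof.* Put $t=\pi N$. Sections of $L^N$ are functions $f$ on $T$ with $f(v+\omega)=a_\omega(v)f(v)$ for $\omega\in\Omega$, where
$$a_\omega(v)=\chi(\omega)^N\exp\big(tH(v,\omega)+\tfrac t2H(\omega,\omega)\big).$$
Forms with values in $L^N$ are described in the same way. For a form $\alpha$ on $T$ and $g\in G$, write $g\alpha=(g^{-1})^*\alpha$. The group $\Lambda$ preserves $\Omega$, $H$ and $\chi$. Its action $f\mapsto\gamma f$ preserves values at $0$, so it is the action of §2.

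**Step 1: what a splitting gives.** Take the Dolbeault complex of $L^N$, and replace its degree zero term by the sheaf of smooth sections vanishing at $0$. The result is a fine resolution of $L^N\otimes I$, because any local $\bar\partial$-primitive can be corrected by a holomorphic section so that it vanishes at $0$. Hence
$$V(B,L^N)=Z^{0,1}\big/\{\bar\partial f: f(0)=0\},$$
where $Z^{0,1}$ is the space of smooth $\bar\partial$-closed $(0,1)$-forms with values in $L^N$. The line $e^*L^N$ consists of the classes $[\bar\partial f]$, and it is parametrized by $f(0)$.

Suppose (1) splits over a finite-index subgroup $\Lambda'$. Then there is a $\Lambda'$-invariant linear functional $\sigma:Z^{0,1}\to\mathbb C$ such that
$$\sigma(\bar\partial f)=f(0)\quad\text{for every smooth section }f.\tag{2}$$
This functional is continuous in the $C^\infty$ topology. Indeed, it vanishes on $\{\bar\partial f:f(0)=0\}$. That subspace has finite codimension and is the image of a continuous map of Fréchet spaces, so it is closed.

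**Step 2: theta series.** Let $\alpha$ be a function or $(0,1)$-form on $T$ whose coefficients are polynomials in $v,\bar v$ times $e^{-t|w|^2}$. For $g\in G$ set
$$\Theta(g\alpha)(v)=\sum_{\omega\in\Omega}a_\omega(v)^{-1}\,(g\alpha)(v+\omega).$$
We have $|a_\omega(v)|=\exp\big(\frac t2H(v+\omega,v+\omega)-\frac t2H(v,v)\big)$ and $H(v,v)+2|w|^2=\|v\|^2$. So, for $(g,v)$ in a compact set, the term indexed by $\omega$ is bounded by a polynomial in $\|\omega\|$ times $\exp\big(-\frac t2\|g^{-1}(v+\omega)\|^2\big)$. The same holds for all its derivatives. The series is therefore smooth in $(g,v)$ and may be differentiated termwise.

The cocycle identity for $a_\omega$ shows that $\Theta(g\alpha)$ is an $L^N$-valued form on $B$. The operator $\Theta$ commutes with $\bar\partial$, because $a_\omega$ is holomorphic. It commutes with $\Lambda$, because $a_{\gamma\omega}(\gamma v)=a_\omega(v)$.

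**Step 3: an identity.** Consider
$$X=w\,\partial_u+\bar u\,\partial_{\bar w},\qquad \eta=u\,e^{-t|w|^2}d\bar w,\qquad \psi=\big(|u|^2-t^{-1}\big)e^{-t|w|^2}.$$
For $z\in\mathbb C$, the real vector field $zX+\bar z\bar X$ generates the flow $\dot u=zw$, $\dot w=\bar zu$, which lies in $\mathrm{SU}(1,1)$. So $X$ belongs to the complexified Lie algebra of $G$. Clearly $\bar\partial\eta=0$. The Lie derivative of $\eta$ is
$$\mathcal L_X\eta=e^{-t|w|^2}\big(w\,d\bar w-t|u|^2w\,d\bar w+u\,d\bar u\big)=\bar\partial\psi.\tag{3}$$

**Step 4: averaging.** Define $J(g)=\sigma(\Theta(g\eta))$. This is a smooth function on the compact manifold $\Lambda'\backslash G$. By (2) and (3), its right derivative along $X$ is
$$(XJ)(g)=-\sigma\big(\Theta(g\,\mathcal L_X\eta)\big)=-\sigma\big(\bar\partial\,\Theta(g\psi)\big)=-\Theta(g\psi)(0).$$
Explicitly,
$$t\,(XJ)(g)=\sum_{\omega\in\Omega}\chi(\omega)^{-N}\big(1-t\,|u(g^{-1}\omega)|^2\big)\,e^{-t\|g^{-1}\omega\|^2/2}.\tag{4}$$

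The term $\omega=0$ equals $1$. Every other term is bounded by an absolute constant times $e^{-t\|g^{-1}\omega\|^2/4}$. So the right side of (4) tends to $1$ as $N\to\infty$, uniformly for $g$ in a compact set. It is left $\Lambda$-invariant and $\Lambda$ is cocompact, so the convergence is uniform on $G$.

Thus the right side of (4) has positive real part everywhere once $N\ge N_0$, where $N_0$ does not depend on $\Lambda'$ or $\sigma$. But $\int_{\Lambda'\backslash G}XJ=0$, by invariance of Haar measure. This is a contradiction. ∎

## 4. A criterion for an infinite congruence kernel

Write $\operatorname{End}^0=\operatorname{End}\otimes\mathbb Q$. Consider the following data.

- **(i)** An abelian scheme $A$ over $\mathcal O$, a CM field $K\subset\operatorname{End}^0(A)$ of degree twice the relative dimension of $A$, and a polarization $\lambda$ whose Rosati involution $*$ is complex conjugation on $K$. Let $K^+$ be the maximal totally real subfield of $K$.
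- **(ii)** A $*$-stable division algebra $D$ with $K\subset D\subset\operatorname{End}^0(A_\kappa)$.
- **(iii)** A matrix $h=\operatorname{diag}(a_1,\dots,a_m)$ with $m\ge2$ and $a_i\in K^+$. We require $\tau(a_i)>0$ for all $i$ and all real embeddings $\tau$ of $K^+$, with the single exception that $\tau_0(a_m)<0$ for one embedding $\tau_0$. We also require the hermitian form $h'=\operatorname{diag}(a_{m-1},a_m)$ on $K^2$ to be anisotropic.

**Theorem 4.** *Given these data, the congruence kernel of any arithmetic subgroup of $\mathbf G=\mathrm{SU}(h,D)$ contains $\mathbb Z_p$.*

*Proof.* Let $\mathbf S=\mathrm{SU}(h',K)$, embedded in $\mathbf G$ through the last two coordinates. It is the norm one group of a quaternion algebra over $K^+$, and
$$\mathbf S(\mathbb R)=\mathrm{SU}(1,1)\times\mathrm{SU}(2)^{[K^+:\mathbb Q]-1}.$$

**The pair $(B,L)$.** Put $B=A^m$. Choose an integer $r>0$ such that $\phi=r\operatorname{diag}(\lambda a_1,\dots,\lambda a_m)$ is a homomorphism $B\to B^\vee$. It is symmetric. Let $L=(1,\phi)^*\mathcal P$, where $\mathcal P$ is the Poincaré bundle. Define
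$$\Gamma=\mathbf G(\mathbb Q)\cap\operatorname{Aut}(B_\kappa),\qquad \Lambda=\mathbf S(\mathbb Q)\cap\operatorname{Aut}(B).$$
These are arithmetic groups, cut out by orders in $M_m(D)$ and $M_m(K)$. Reduction embeds $\Lambda$ in $\Gamma$. It suffices to prove the theorem for this $\Gamma$.

The unitarity of $\gamma$ with respect to $h$ says that $\gamma^\vee\phi\gamma=\phi$. This implies
$$\gamma^*L=(\gamma,\phi\gamma)^*\mathcal P\cong(1,\gamma^\vee\phi\gamma)^*\mathcal P=L.$$
Hence $\Gamma\le\operatorname{Aut}(B_\kappa,L_\kappa)$ and $\Lambda\le\operatorname{Aut}(B,L)$.

**The complex fiber.** Choose a field embedding $k\hookrightarrow\mathbb C$. The Lie algebra of $A_{\mathbb C}$ is a sum of eigenlines for $K^+$, one for each $\tau$. They are orthogonal for the positive hermitian form $H_\lambda$ of the polarization.

The hermitian form of $L_{\mathbb C}$ is $2r\sum_iH_\lambda(a_iv_i,v_i)$. By (iii), it has signature $(1,1)$ on the $\tau_0$-eigenspace of the last two factors, and it is positive definite on the orthogonal complement. So we are in the situation of §3, and $\mathbf S(\mathbb R)$ is a closed cocompact subgroup of $G$. Since $h'$ is anisotropic, $\Lambda$ is a cocompact lattice in $\mathbf S(\mathbb R)$, and hence in $G$.

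Fix $N$ as in Proposition 3 and put $W=V(B,L^N)\otimes_{\mathcal O}k$. By flat base change and that proposition:

> $(\dagger)$ $W$ contains a line fixed by $\Lambda$, and no finite-index subgroup of $\Lambda$ preserves a complement to it.

By Proposition 2, the action on $W$ extends to a continuous homomorphism $\rho:\overline\Lambda\to\mathrm{GL}(W)$, where $\overline\Lambda\subset\widehat\Gamma$.

**The congruence kernel.** Let $C'=\overline\Lambda\cap C(\Gamma)$. This is the kernel of $\overline\Lambda\to\mathbf S(\mathbb A_f)$. The image of that map is open, by strong approximation [PR, Theorem 7.12].

Suppose $\rho(C')$ is finite. Choose an open pro-$p$ subgroup $P<\mathrm{GL}(W)$ with $P\cap\rho(C')=1$. The restriction of $\rho$ to $\rho^{-1}(P)$ then descends to a continuous homomorphism $U\to P$, where $U$ is a compact open subgroup of $\mathbf S(\mathbb A_f)$.

Shrink $U$ to a product $\prod_vU_v$ over the finite places of $K^+$. We may arrange that for each $v\nmid p$, the group $U_v$ is either pro-$\ell$ with $\ell\ne p$, or is $\mathrm{SL}_2(\mathcal O_v)$ with residue field of size greater than $3$. The latter groups are perfect. In both cases $U_v$ has trivial image in $P$.

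So the homomorphism factors through $U_p=\prod_{v\mid p}U_v$. This is a $p$-adic Lie group with semisimple Lie algebra, and continuous homomorphisms of $p$-adic Lie groups are analytic. By Weyl's complete reducibility theorem, the fixed line in $W$ has a $k$-linear complement invariant under the Lie algebra. This complement is invariant under an open subgroup of $U_p$, and hence under a finite-index subgroup of $\Lambda$. This contradicts $(\dagger)$.

Therefore $\rho(C')$ is infinite. Being compact, it meets a torsion-free open pro-$p$ subgroup of $\mathrm{GL}(W)$ nontrivially. So some procyclic subgroup of $C'$ maps onto $\mathbb Z_p$. Its Sylow $p$-subgroup is a copy of $\mathbb Z_p$ in $C(\Gamma)$. ∎

## 5. Proofs of Theorems A and B

In each case we construct the data (i)–(iii). We enlarge $k$ freely, so that CM abelian varieties have good reduction and all endomorphisms of their reductions are defined over $\kappa$.

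### Proof of Theorem A

Choose an imaginary quadratic field $K_0$ in which $p$ is inert. Let $A_0/\mathcal O$ be an elliptic curve with complex multiplication by $K_0$. By Deuring's theorem its reduction is supersingular, with endomorphism algebra $D_p$. The Rosati involution is quaternionic conjugation.

Let $A=A_0\otimes_{\mathbb Z}\mathcal O_F\cong A_0^{[F:\mathbb Q]}$. Polarize it by the tensor product of the principal polarization of $A_0$ with the positive definite form $\operatorname{Tr}_{F/\mathbb Q}(xy)$. Then
$$K=K_0\otimes F\subset\operatorname{End}^0(A),\qquad D=D_p\otimes F\subset\operatorname{End}^0(A_\kappa).$$
Multiplication by an element of $F$ is self-adjoint for the trace form. So the Rosati involution restricts to quaternionic conjugation on $D$. This gives (i) and (ii), with $K^+=F$.

The lattice is defined by a hermitian form $h$ on $D^{n+1}$. Diagonalize $h$; its entries then lie in $F$. Scaling $h$ by an element of $F^\times$ does not change its unitary group. After scaling and reordering, the sign condition in (iii) holds.

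If $F\ne\mathbb Q$, then $h'$ is definite at some real place, so it is anisotropic. If $F=\mathbb Q$, every positive rational number is a reduced norm from $D$, so we may take $h=\operatorname{diag}(1,\dots,1,-p)$. Then $h'=\operatorname{diag}(1,-p)$ is anisotropic over $K_0$, because the inert prime $p$ is not a norm. Theorem 4 applies. ∎

### Proof of Theorem B

**The field $K$.** Let $F$ be the maximal totally real subfield of $E$. Let $K^+\supset F(a)$ be maximal among the subfields of $D$ fixed pointwise by $*$, and put $K=K^+E$. The centralizer of $K$ is spanned over $E$ by its $*$-fixed elements, and these lie in $K^+$ by maximality. So $K$ is a maximal subfield of $D$. Since $*$ is positive, $K^+$ is totally real, and $K$ is a CM field on which $*$ is complex conjugation.

**The CM type.** Because $D$ has an involution of the second kind, $\operatorname{inv}_wD+\operatorname{inv}_{\bar w}D=0$ for every finite place $w$ of $E$, and $\operatorname{inv}_wD=0$ if $w=\bar w$. So for $w\mid p$ we can choose rational numbers $s_w\in[0,1]$ with
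$$s_w+s_{\bar w}=1,\qquad s_w[E_w:\mathbb Q_p]\equiv\operatorname{inv}_wD\pmod{\mathbb Z}.$$
Since $K$ splits $D$, the number $s_w[K_u:\mathbb Q_p]$ is an integer for each place $u\mid w$ of $K$.

Hence there is a CM type $\Phi\subset\operatorname{Hom}(K,\overline{\mathbb Q}_p)$ containing exactly $s_w[K_u:\mathbb Q_p]$ of the embeddings that induce $u$. For a pair $u\ne\bar u$, choose that many embeddings at $u$ and add the conjugates of the others. For $u=\bar u$ we have $s_w=\frac12$, and we choose one embedding from each conjugate pair.

**The algebra $D$.** Let $A/\mathcal O$ have CM type $(K,\Phi)$. Let $\pi\in K$ be the Frobenius of $A_\kappa$, and let $q=|\kappa|$, so that $\pi\bar\pi=q$. The Shimura–Taniyama formula [Ta] gives $\operatorname{ord}_u(\pi)/\operatorname{ord}_u(q)=s_w$.

This ratio depends only on $w$, and $\pi$ is a unit away from $p$. So $\pi^j=\alpha\varepsilon$ for some $j\ge1$, some $\alpha\in E$ and some unit $\varepsilon$ of $K$. Then $\pi^{2j}/q^j=(\alpha/\bar\alpha)(\varepsilon/\bar\varepsilon)$, and $\varepsilon/\bar\varepsilon$ is a root of unity. Thus a power of $\pi$ lies in $E$. After enlarging $k$, we have $\pi\in E$.

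By Tate's theorem [Ta], $\operatorname{End}^0(A_\kappa)$ is central simple over $\mathbb Q(\pi)$. It splits at the finite places not above $p$, and at $v\mid p$ its invariant is
$$\frac{\operatorname{ord}_v\pi}{\operatorname{ord}_vq}\,[\mathbb Q(\pi)_v:\mathbb Q_p].$$
The centralizer of $E$ in this algebra is therefore central simple over $E$, with the same local invariants as $D$. It has $K$ as a maximal commutative subalgebra, so it has degree $d$ and is isomorphic to $D$. By Skolem–Noether we may identify it with $D$ compatibly with $K$.

**The polarization.** Choose a polarization $\lambda_0$ of $A$ whose Rosati involution $\dagger$ is complex conjugation on $K$. Then $\dagger$ preserves $E$, hence also $D$, and it agrees with $*$ on $K$. So $x^\dagger=b^{-1}x^*b$ for some nonzero $b\in K^+$.

Both involutions are positive, so $b$ is definite at each real place of $F$. After multiplying $b$ by an element of $F^\times$, it is totally positive. A positive integer multiple $\lambda$ of $\lambda_0b^{-1}$ is then a polarization of $A$ that induces $*$ on $D$.

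This gives (i) and (ii). The hypothesis on $a$ is the sign condition in (iii). Finally, $K^+\ne\mathbb Q$ because $d\ge2$, so $h'$ is definite at some real place and is anisotropic. Theorem 4 applies. ∎

## 6. Congruence RFRS towers

### Weyl vectors

We first state the result of Borcherds that we use. Let $M_0$ be an even positive definite lattice. Let
$$\varphi=\sum_{j\ge0,\ x\in M_0^\vee}f(j,x)\,q^j\zeta^x$$
be a weak Jacobi form of weight $0$ and index $M_0$ with integer coefficients.

Let $M$ be the sum of a hyperbolic plane and $M_0(-1)$. Write elements of its dual lattice $M^\vee$ as $\nu=(a,x,b)$, with $a,b\in\mathbb Z$ and $x\in M_0^\vee$, so that $(\nu,\nu)=2ab-(x,x)$.

Put $c(\nu)=f(ab,x)$. This number depends only on $(\nu,\nu)$ and on $\nu$ modulo $M$. It satisfies $c(-\nu)=c(\nu)$, and it vanishes when $(\nu,\nu)$ is sufficiently negative. The *walls* are the hyperplanes $\nu^\perp$ with $(\nu,\nu)<0$ and $c(\nu)\ne0$. Only finitely many such $\nu$ have walls meeting a given compact subset of the hyperbolic space of $M$.

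**Theorem (Borcherds).** *Let $\delta=\frac1{24}\sum_xf(0,x)$. There are a point $o$ of hyperbolic space lying on no wall, and a vector $\xi=(\delta,\xi_0,\delta)\in M\otimes\mathbb Q$, such that*
$$\gamma\xi-\xi=\sum_{\substack{\nu\in M^\vee\\ (\nu,o)>0>(\nu,\gamma o)}}c(\nu)\,\nu\tag{5}$$
*for every $\gamma\in\mathrm O^+(M)$ that acts trivially on $M^\vee/M$.*

Here $\xi$ is the Weyl vector of the chamber containing $o$, and (5) is the wall-crossing formula for Weyl vectors [Bo, §§6 and 10, especially Theorems 10.3 and 10.4]. For the formulation with Jacobi forms and the coordinates of $\xi$, see [Gr, Proposition 2.2 and Theorem 3.1].

The right side of (5) counts crossings with hyperplanes, which is homological information. If $\xi$ has denominators, the left side detects deeper congruences.

### Proof of Theorem C

Let $\vartheta$ be the odd Jacobi theta function. The quotient
$$\vartheta(\tau,3z)/\vartheta(\tau,z)=(\zeta+1+\zeta^{-1})+O(q)$$
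is a weak Jacobi form of weight $0$ and index $4$ with integer coefficients. Take
$$\varphi=\prod_{i=1}^{n-1}\frac{\vartheta(\tau,3z_i)}{\vartheta(\tau,z_i)}.$$
Then $M_0^\vee=\mathbb Z^{n-1}$ with $(x,x)=|x|^2/8$, and $M_0=8\mathbb Z^{n-1}$. Moreover
$$\delta=3^{n-1}/24=3^{n-2}/8.$$

Use the coordinates $(y_0,y_1,y_2,\dots,y_n)=(a+4b,\ a-4b,\ x)$. Then
$$8(\nu,\nu)=y_0^2-y_1^2-\dots-y_n^2.$$
Let $Y=\mathbb Z^{n+1}$ be the standard lattice in these coordinates, with basis $e_0,\dots,e_n$. We have
$$8Y\subset M\subset M^\vee\subset Y.$$
So if $8\mid N$, every $\gamma\in\Gamma(N)$ satisfies $(\gamma-1)M^\vee\subset M$. Hence $\gamma$ preserves $M$ and $c$, and it satisfies (5).

For $\mu\in Y/NY$ and points $o_1,o_2$ lying on no wall, consider the finite sum
$$i_\mu(o_1,o_2)=\sum_{\nu\in M^\vee\cap\mu}c(\nu)\big(\mathbf 1_{(\nu,o_1)>0}-\mathbf 1_{(\nu,o_2)>0}\big)\in\mathbb Z.$$
It is $\Gamma(N)$-invariant, and $i_\mu(o_1,o_2)+i_\mu(o_2,o_3)=i_\mu(o_1,o_3)$. Therefore $\gamma\mapsto i_\mu(o,\gamma o)$ is a homomorphism $\Gamma(N)\to\mathbb Z$. By (5) and the symmetry $c(-\nu)=c(\nu)$,
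$$2(\gamma-1)\xi=\sum_{\nu}c(\nu)\big(\mathbf 1_{(\nu,o)>0}-\mathbf 1_{(\nu,\gamma o)>0}\big)\nu\ \equiv\ \sum_\mu i_\mu(o,\gamma o)\,\mu\pmod{NY}.$$

Put $\Delta=\Gamma(N)^{(1)}_r$ and
$$\Sigma=\{v\in\mathbb Q^{n+1}:(\gamma-1)v\in NY\text{ for all }\gamma\in\Delta\}.$$
The group $\Sigma$ contains $Y$. It contains $2\xi$, because all the homomorphisms above vanish on $\Delta$. It is invariant under $\mathrm O(n,1;\mathbb Z)$, because $\Delta$ is normal in that group.

The first two coordinates of $2\xi$ are $y_0=5\cdot3^{n-2}/4$ and $y_1=-3^{n-1}/4$. Subtract from $2\xi$ its image under the sign change of $y_0$, and then do the same for $y_1$. This shows that $\Sigma$ contains odd multiples of $e_0/2$ and of $e_1/2$, and hence contains $e_0/2$ and $e_1/2$. Permuting $y_1,\dots,y_n$ gives $\frac12Y\subset\Sigma$. This says that $\Delta\le\Gamma(2N)$. ∎

### Proof of Corollary D

Scale $q$ so that it has $n$ positive squares at the distinguished place and is positive definite at the others. Then the rational form $\operatorname{Tr}_{F/\mathbb Q}q$ has exactly one negative square. Diagonalize it. Every positive rational number is a sum of four squares, and every negative one is a difference of two squares. So the form embeds in the standard rational form of signature $(r,1)$, for some $r$.

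Extending isometries by the identity on the orthogonal complement gives an injective $\mathbb Q$-morphism
$$\iota:\operatorname{Res}_{F/\mathbb Q}\mathrm{SO}(q)\to\mathrm{SO}(r,1),$$
with $\iota(\Gamma)\subset\mathrm{SO}^+(r,1)$. This reduction is the one suggested in [AS, §4].

For $j\ge3$, the groups $\Gamma_j=\Gamma\cap\iota^{-1}(\Gamma(2^j))$ are torsion-free congruence subgroups of $\Gamma$. They are normal in $\Gamma_3$ and have trivial intersection. By Theorem C,
$$\iota\big((\Gamma_j)^{(1)}_r\big)\le\Gamma(2^j)^{(1)}_r\le\Gamma(2^{j+1}).$$
So they form a RFRS tower. This proves part 1.

For $n\ge3$ the first $\ell^2$-Betti number of $\Gamma$ vanishes. Kielak's theorem [Ki, Theorem 5.3] then gives a finite-index subgroup that maps onto $\mathbb Z$ with finitely generated kernel. For $n=3$, Agol's theorem [Ag, Theorem 5.1] gives a cover that fibers over the circle. In both theorems the subgroup can be taken from the given RFRS tower, as recorded in [AS, §1]. This proves parts 2 and 3.

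For a Bianchi group, take $q$ to be minus the determinant on $2\times2$ hermitian matrices over $\mathbb Q(\sqrt{-d})$. The map $\operatorname{Res}_{\mathbb Q(\sqrt{-d})/\mathbb Q}\mathrm{SL}_2\to\mathrm{SO}(q)$ is a $\mathbb Q$-morphism. So the $\Gamma_j$ are congruence subgroups of $\mathrm{PSL}_2(\mathcal O_d)$ in the usual sense. ∎

## References

- [Ag] I. Agol, *Criteria for virtual fibering*, J. Topol. 1 (2008).
- [AS] I. Agol and M. Stover, *Congruence RFRS towers*, with an appendix by M. H. Şengün, arXiv:1912.10283.
- [BK] A. Baumann and H. Kammeyer, *Congruence rigidity of algebraic groups*, arXiv:2605.03107.
- [BMS] H. Bass, J. Milnor and J.-P. Serre, *Solution of the congruence subgroup problem for $\mathrm{SL}_n$ $(n\ge3)$ and $\mathrm{Sp}_{2n}$ $(n\ge2)$*, Publ. Math. IHÉS 33 (1967).
- [Bo] R. Borcherds, *Automorphic forms with singularities on Grassmannians*, Invent. Math. 132 (1998).
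- [EK] V. Emery and I. Kim, *Quaternionic hyperbolic lattices of minimal covolume*, arXiv:1802.07776.
- [Gr] V. Gritsenko, *24 faces of the Borcherds modular form $\Phi_{12}$*, arXiv:1203.6503.
- [Kat] N. Katz, *Serre–Tate local moduli*, in Lecture Notes in Math. 868 (1981).
- [Kaz] D. Kazhdan, *Some applications of the Weil representation*, J. Analyse Math. 32 (1977).
- [Ki] D. Kielak, *Residually finite rationally solvable groups and virtual fibring*, J. Amer. Math. Soc. 33 (2020).
- [KK] H. Kammeyer and S. Kionke, *Adelic superrigidity and profinitely solitary lattices*, arXiv:2010.09562.
- [KS] G. Kings and J. Sprang, *Eisenstein–Kronecker classes, integrality of critical values of Hecke $L$-functions and $p$-adic interpolation*, arXiv:1912.03657.
- [LM] J.-S. Li and J. Millson, *On the first Betti number of a hyperbolic manifold with an arithmetic fundamental group*, Duke Math. J. 71 (1993).
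- [Lu1] A. Lubotzky, *Group presentation, $p$-adic analytic groups and lattices in $\mathrm{SL}_2(\mathbb C)$*, Ann. of Math. 118 (1983).
- [Lu2] A. Lubotzky, *Some more non-arithmetic rigid groups*, arXiv:1105.4785.
- [Mi] J. Millson, *On the first Betti number of a constant negatively curved manifold*, Ann. of Math. 104 (1976).
- [Mu] D. Mumford, *Abelian Varieties*, Oxford University Press, 1970.
- [PR] V. Platonov and A. Rapinchuk, *Algebraic Groups and Number Theory*, Academic Press, 1994.
- [RV] M. S. Raghunathan and T. N. Venkataramana, *The first Betti number of arithmetic groups and the congruence subgroup problem*, Contemp. Math. 153 (1993).
- [Se] J.-P. Serre, *Le problème des groupes de congruence pour $\mathrm{SL}_2$*, Ann. of Math. 92 (1970).
- [Ta] J. Tate, *Classes d'isogénie des variétés abéliennes sur un corps fini (d'après T. Honda)*, Séminaire Bourbaki, exposé 352 (1968).
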